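\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
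\DeclareMathOperator{\dist}{dist}

\title{Three-Dimensional Instability of Steady Vortex Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a steady vortex ring without swirl of the incompressible Euler equations in $\R^3$, with a core filled by nested closed streamlines. If the streamlines at the center of the core are non-circular ellipses, we prove that there is an unstable eigenvalue at every sufficiently large azimuthal wave number, and that the ring is nonlinearly orbitally unstable in the energy norm. The nonlinear step is a Lyapunov--Perron argument for the Lagrangian map of the core, with the vorticity frozen in the labels. The assumption is verified for thin rings with general vorticity profiles. In particular, Kelvin's vortex ring is unstable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the incompressible Euler equations
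\begin{equation}\label{E:Euler}
u_t+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0\qquad\text{in }\R^3
\end{equation}
near a steady vortex ring. Our purpose is to prove that such rings are unstable, both spectrally and nonlinearly, under perturbations which break the axial symmetry.

The stability of vortex rings was the premise of Kelvin's theory of vortex atoms \cite{Ke}, and J.~J.~Thomson \cite{Th} found thin rings to be stable to long waves. In experiments, however, short waves grow around a ring. Widnall, Bliss and Tsai \cite{WBT,WT} explained this by formal asymptotics for the thin ring with uniform vorticity profile, known as Kelvin's ring. A second mechanism was found, also formally, by Fukumoto and Hattori \cite{FH}. The Widnall instability is now viewed as a case of the elliptic instability \cite{Pi,Ba,Wa}.

The rigorous theory is mostly axisymmetric. Steady rings were constructed in \cite{Fr70,FB,No72}. Orbital stability under axisymmetric perturbations without swirl was proved for Hill's vortex in \cite{Ch} and for Kelvin's ring in \cite{CQYZZ}. The unstable ring-like flows of \cite{ABC} are maintained by a force and inherit their instability from an unstable planar vortex. For straight columns, spectral stability is proved in \cite{GS20} without axial flow, and instability in \cite{AO} with axial flow. For three-dimensional perturbations of a ring, the main rigorous tool has been the short-wave method \cite{LH,FV}. It gives growth of the linearized evolution, but on wave packets whose wavelength must shrink as the time interval grows. Thus it produces neither an eigenvalue nor a nonlinear departure of fixed size in the energy norm. To our knowledge both have remained open, even for Kelvin's ring.

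We establish both, using the idea of Lin and Zeng \cite{LZ} as developed by Lin, Wang and Zeng \cite{LWZ}. They factor the Lagrangian map through the steady flow and freeze the transported quantity in the labels. The resulting equation loses no derivatives, and it can be integrated from $t=-\infty$ when the decay rate dominates the stretching of the steady flow. Their theorems require a spectral gap which is large relative to this stretching, and no such gap is known for rings. We apply the idea on the vortex core alone, where the stretching is polynomial.

\medskip\noindent
$\bullet$ {\bf Equilibrium.} Let $(r,\ph,z)$ be cylindrical coordinates and $\p_\ph=re_\ph$. In the frame moving with its speed $W$, a steady ring is given by a Stokes stream function $\psi(r,z)$ with
\begin{equation}\label{E:ring}
U=\nabla\psi\times\nabla\ph=-We_z+\curl(-\Delta)^{-1}\omega_0,\quad \omega_0=q\,\p_\ph,\quad q=f(\psi)1_D,\quad \psi|_{\p D}=0 .
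\end{equation}
Here $D$ is a bounded domain with $\bar D\subset\{r>0\}$ and $f$ is smooth. We allow $f(0)\neq0$, so the vorticity may jump across $\p D$. The \emph{core} $\cT$ is obtained by rotating $D$ about the axis. We use the following conditions.
\begin{itemize}
\item[(R)] $\bar D$ is diffeomorphic to a closed disc, $\psi\in C^\infty(\bar D)$, and the only critical point of $\psi$ in $\bar D$ is a nondegenerate maximum $x_c\in D$.
\item[(E)] The Hessian of $\psi$ at $x_c$ is not a multiple of the identity.
\end{itemize}
Let $U_0=U+We_z\in L^2(\R^3)$, and let $\cO$ be the set of all images of $U_0$ under rigid motions.

\medskip\noindent
$\bullet$ {\bf Linearization.} Let $\bP$ be the Leray projection on $\R^3$. For a displacement field $y$ on $\cT$, put
\begin{equation}\label{E:L}
Ly=-U\cdot\nabla y+y\cdot\nabla U+P(y\times\omega_0),\qquad\text{where }\ Pm=\bP(1_\cT m)|_\cT .
\end{equation}
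A field has \emph{wave number} $n$ if its cylindrical components are $e^{in\ph}$ times functions of $(r,z)$. We call $\lambda$ an \emph{unstable eigenvalue} with wave number $n$ if $\re\lambda>0$ and $Ly_\lambda=\lambda y_\lambda$ for some $0\ne y_\lambda\in C^\infty(\bar\cT)$ of wave number $n$. In this case $v=\bP(y_\lambda\times\omega_0)$ is a nonzero, piecewise smooth, finite energy solution of
\begin{equation}\label{E:lin}
\lambda v+U\cdot\nabla v+v\cdot\nabla U+\nabla p=0,\qquad\nabla\cdot v=0;
\end{equation}
see Subsection \ref{SS:coord}.

\medskip\noindent
$\bullet$ {\bf Main results.} The first theorem turns any unstable eigenvalue into an orbit leaving the ring.

\begin{theorem}\label{T:NL}
Assume (R). Let $\lambda$ be an unstable eigenvalue, $\sigma=\re\lambda$, and let $k\ge3$ be an integer. There exist $t_0\le0$, a solution $u(t)$, $t\le t_0$, of \eqref{E:Euler} which is uniformly Lipschitz in $x$, and volume preserving embeddings $Y(t)\in H^k(\cT,\R^3)$ with the following properties.
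\begin{enumerate}
\item $\curl u(t)$ is the push-forward of $\omega_0$ by $Y(t)$, and
\[
\|Y(t)-\id-2\re(e^{\lambda t}y_\lambda)\|_{H^k(\cT)}\le Ce^{3\sigma t/2}.
\]
\item $\|u(t)-U\|_{L^2}\le Ce^{\sigma t}$. If $\omega_0\in C^\infty(\R^3)$, then also $\|u(t)-U\|_{H^k(\R^3)}\to0$ as $t\to-\infty$.
\item $\dist_{L^2}(u(t_0)+We_z,\cO)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:Lin}
Assume (R) and (E). There exist $\sigma_0>0$ and $n_0$ such that for every $n\ge n_0$ there is an unstable eigenvalue $\lambda_n$ with wave number $n$ and $\re\lambda_n>\sigma_0$.
\end{theorem}

No thinness is assumed in these theorems. To describe thin rings, suppose that length and time have been scaled so that $\psi$ attains its maximum over $D$ at $(1/\ep,0)$, and write
\[
x=(r-1/\ep,\,z),\qquad \Psi_\ep(x)=\ep\psi,\qquad q=\ep f_\ep(\Psi_\ep)1_D .
\]
We call a family of rings with $\ep\to0$ \emph{thin} if $D\subset\{|x|<2\}$ and
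\begin{equation}\label{E:thin}
\Psi_\ep\to\Psi_0\ \text{ in }C^1(\{|x|\le3\}),\qquad f_\ep\to f_0\ \text{ in }C^3([0,b])\ \text{ for some }b>\Psi_0(0),
\end{equation}
where $\Psi_0$ is radial, $\Psi_0(1)=0$, $\Psi_0'<0$ away from the origin, and $f_0(\Psi_0(0))>0$. In other words, the cross-section converges to a circular vortex. Kelvin's rings \cite{Fr70,Fr72,CQYZZ} are the case $f_\ep\equiv1$, with $\Psi_0$ the Rankine vortex.

\begin{theorem}\label{T:thin}
In every thin family, (R) and (E) hold for all sufficiently small $\ep$.
\end{theorem}

Translating time in Theorem \ref{T:NL} and returning to the fixed frame gives the following.

\begin{corollary}\label{C:main}
Consider a ring satisfying (R) and (E), for instance a sufficiently thin Kelvin ring, and let $k\ge3$. There exist $\delta,C>0$ such that for every $\eta\in(0,\frac12)$ there is a Lipschitz solution of \eqref{E:Euler} on an interval $[0,T]$, $T\le C\log(1/\eta)$, with
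\[
\|u(0)-U_0\|_{L^2}<\eta,\qquad \dist_{L^2}(u(T),\cO)\ge\delta .
\]
Its initial vorticity is the push-forward of $\omega_0$ by a volume preserving map which is $\eta$-close to the identity in $H^k(\cT)$.
\end{corollary}

\begin{remark}
The ring with stream function $\psi(r,-z)$ also satisfies (R) and (E). Applying the theorems to it, and then reversing $z$ and $t$, we obtain solutions outside $\cO$ which exist for all positive times and converge exponentially to the ring.
\end{remark}

The results do not cover rings with swirl, nor Hill's vortex, whose core meets the axis and violates (R). If a ring satisfies (R) but not (E), we only obtain the instability criterion in Proposition \ref{P:crit}.

In Section \ref{S:Lag} we write \eqref{E:Euler} as a semilinear equation for an embedding of the core. The vorticity plays the role which the density has in \cite{LWZ}, and the treatment of the Hodge projection follows that paper. In Section \ref{S:NL} we show that at each fixed wave number $\lambda-L$ has a meromorphic right inverse in $\re\lambda>0$. Reductions of this kind, by integration along trajectories, are used in two dimensions in \cite{Li,LWZ}. An expansion to high order, as in Grenier \cite{Gr}, then supplies the fast decay needed for the Lyapunov--Perron equation.

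Theorem \ref{T:Lin} is proved in Section \ref{S:Lin}. The zeros of a certain determinant are eigenvalues, and its logarithm is at most $Cn$. We compute the limit of the logarithm divided by $n$ for large $\re\lambda$. Without eigenvalues this limit would continue harmonically across the short-wave growth rates, which Jensen's formula forbids. The reasoning is related to Sj\"ostrand's lower bounds for resonances \cite{Sj}. Thin rings are treated in Section \ref{S:thin}.

\medskip\noindent
{\bf Notations.} We identify $1$-forms with vector fields through the Euclidean metric, but distinguish their Lie derivatives $\cL_U$. Fields denoted by $m$, vector potentials, and cross products with $\omega_0$ are regarded as $1$-forms. $H^k_n$ is the subspace of $H^k(\cT,\C^3)$ of wave number $n$, and $L^2_n=H^0_n$. The Hilbert--Schmidt norm is $\|\cdot\|_{HS}$, $\langle a\rangle=(1+a^2)^{1/2}$, and $a\lesssim b$ means $a\le Cb$.

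\section{Analysis in Lagrangian coordinates on the vortex core}\label{S:Lag}

Condition (R) is assumed in Sections \ref{S:Lag}--\ref{S:Lin}.

\subsection{The steady flow on the core}\label{SS:coord}

The meridional flow is Hamiltonian for the area form $r\,dr\wedge dz$. We use the isochore Morse lemma \cite{CV} near $x_c$ and action-angle variables elsewhere. This gives a smooth diffeomorphism of the closed unit disc onto $\bar D$ such that, in polar coordinates $(s,\theta)$ of the disc, $\psi$ depends only on $s$ and
\begin{equation}\label{E:aa}
U=\nu(s)\p_\theta,\qquad \nu>0\ \text{ a smooth function of }s^2\in[0,1].
\end{equation}
Hence each derivative of the flow $\Phi_t$ of $U$ grows at most polynomially in $t$ on $\bar\cT$. For $\re\lambda>0$, the operator
\[
R_\lambda=(\lambda+\cL_U)^{-1}=\int_0^\infty e^{-\lambda\tau}(\Phi_\tau)_*\,d\tau
\]
on functions and $1$-forms is therefore bounded on every $H^k(\cT)$ and holomorphic in $\lambda$. Its norm is $O(1/\re\lambda)$ for $\re\lambda\ge1$. It commutes with $d$ and with restriction of functions to $\p\cT$. We write $\tilde R_\lambda$ for the corresponding operator on vector fields. Since $\Phi_t$ preserves $\omega_0$ and the volume,
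\begin{equation}\label{E:comm}
(\tilde R_\lambda y)\times\omega_0=R_\lambda(y\times\omega_0).
\end{equation}

This explains \eqref{E:lin}. If $Ly=\lambda y$ and $v=\bP(y\times\omega_0)$, then $y=\tilde R_\lambda v$. So $v\neq0$, and $m=y\times\omega_0$ solves $(\lambda+\cL_U)m=v\times\omega_0$. This equation holds in all of $\R^3$ because $U$ is tangent to $\p\cT$. Now $m-v$ is a gradient, $\cL_U$ maps gradients to gradients, and $\cL_Uv-v\times\omega_0=U\cdot\nabla v+v\cdot\nabla U$ for the $1$-form $v$.

Let $\cH^k=H^k(\cT)\oplus H^k(\R^3\setminus\bar\cT)$. By the regularity theory for transmission problems \cite[Ch.~4]{Mc},
\begin{equation}\label{E:trans}
\p_i\p_j\Delta^{-1}\ \text{ is bounded on }\cH^k\ \text{ for every integer }k\ge0 .
\end{equation}
In particular $U_0\in\cH^k$ for all $k$, and $P$ is bounded on $H^k(\cT)$.

\subsection{The Euler equations as a semilinear equation}

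Let $k\ge3$ and $Y=\id+y$, with $y$ small in $H^k(\cT,\R^3)$. Define
\[
\omega_Y=\Big(\frac{DY\,\omega_0}{\det DY}\Big)\circ Y^{-1}\,1_{Y(\cT)},\qquad u_Y=-We_z+\curl(-\Delta)^{-1}\omega_Y,\qquad \cV(y)=u_Y\circ Y .
\]

\begin{lemma}\label{L:V}
The map $\cV$ is real analytic from a neighborhood of $0$ in $H^k(\cT)$ to $H^k(\cT)$. It commutes with rotations about the axis, and
\[
\cV(0)=U,\qquad \cV'(0)y=y\cdot\nabla U+P(y\times\omega_0).
\]
Moreover $\|\nabla u_Y\|_{L^\infty}\le C$ and $\|u_Y-U\|_{L^2}\le C\|y\|_{H^k}$.
\end{lemma}

\begin{proof}
Extend $y$ to $H^k(\R^3)$ by a bounded linear operator with values supported in a fixed ball. Let $\cQ=1-\bP=\nabla\Delta^{-1}\nabla\cdot$ and $\cQ_yg=(\cQ(g\circ Y^{-1}))\circ Y$. A change of variables gives $\cQ_yg=(DY)^{-T}\nabla\pi$, where
\[
\nabla\cdot(a\nabla\pi)=\nabla\cdot(a\,(DY)^Tg),\qquad a=(\det DY)(DY)^{-1}(DY)^{-T}.
\]
Therefore
\[
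\cQ_y=(DY)^{-T}\big(1+\cQ(a-1)\big)^{-1}\cQ\,a\,(DY)^T .
\]
Since $\cH^{k-1}$ is an algebra, \eqref{E:trans} and the Neumann series show that $\cQ_y$ is a bounded operator on $\cH^{k-1}$ depending analytically on $y$.

The field $((DY)^{-T}U_0)\circ Y^{-1}\in L^2$ has curl $\omega_Y$. Hence
\[
u_Y\circ Y+We_z=(1-\cQ_y)(DY)^{-T}U_0
\]
is analytic with values in $\cH^{k-1}$. As $U$ is Lipschitz, the $L^2$ estimate follows. To gain a derivative, note that the entries of $\nabla u_Y$ are linear combinations of the components of $\cQ((\omega_Y)_le_j)$, and that $\omega_Y\circ Y\in\cH^{k-1}$ is analytic in $y$. So $(\nabla u_Y)\circ Y$ is analytic in $\cH^{k-1}\subset L^\infty$, and so is $D(u_Y\circ Y)=((\nabla u_Y)\circ Y)DY$.

The equivariance is clear from the definition. The derivative of $\omega_{\id+\tau y}$ at $\tau=0$ is $\curl(y\times\omega_0)$ in distributions, so that of $u_{\id+\tau y}$ is $\bP(y\times\omega_0)$. The chain rule inside $\cT$ gives $\cV'(0)$.
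\end{proof}

\begin{lemma}\label{L:equiv}
Suppose that $y\in C(I,H^k(\cT))$ is small and solves
\begin{equation}\label{E:semi}
y_t+U\cdot\nabla y=\cV(y)-U .
\end{equation}
Then $u=u_{Y(t)}$ solves \eqref{E:Euler}, and $X(t)=Y(t)\circ\Phi_t$ satisfies $X_t=u\circ X$.
\end{lemma}

\begin{proof}
The last identity restates \eqref{E:semi}. By the invariance of $\omega_0$ under $\Phi_t$, for every test field $\zeta$,
\[
\int\omega_Y\cdot\zeta\,dx=\int_\cT(\zeta\circ X)\cdot DX\,\omega_0\,dx .
\]
The time derivative of the right side is $\int\big((u\cdot\nabla\zeta)\cdot\omega_Y+(\omega_Y\cdot\nabla u)\cdot\zeta\big)dx$. This is the weak form of the curl of \eqref{E:Euler}.
\end{proof}

The linearization of \eqref{E:semi} at $y=0$ is $y_t=Ly$.

\section{Unstable orbits: proof of Theorem \ref{T:NL}}\label{S:NL}

\subsection{Linearization at a fixed wave number}

For $m\in L^2_n$ let
\[
Am=\big(\curl(-\Delta)^{-1}(1_\cT m)\big)\big|_\cT,\qquad A_\ph m=Am\cdot\p_\ph .
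\]
Then $\curl Am=Pm$, and $A:H^k(\cT)\to H^{k+1}(\cT)$ is bounded by \eqref{E:trans}. Both $A$ and $P$ vanish on $dH^1_0(\cT)$. Cartan's formula for $\cL_{\omega_0}Am$ reads, in $\cT$,
\begin{equation}\label{E:Cartan}
Pm\times\omega_0=G_nm-d(qA_\ph m),\qquad G_nm=inq\,Am+(A_\ph m)\,dq .
\end{equation}
Fix an extension operator $E$ which preserves wave numbers and is bounded from $H^{k+1/2}(\p\cT)$ to $H^{k+1}(\cT)$ for all $k\ge0$. For example, extend $e^{ij\theta+in\ph}$ as $s^{|j|+|n|}e^{ij\theta+in\ph}$ and cut off near $s=0$. Define
\[
K_n(\lambda)=K_n'(\lambda)+K_n''(\lambda),\qquad K_n'=R_\lambda G_n,\qquad K_n''m=-dE\big(R_\lambda(qA_\ph m)|_{\p\cT}\big).
\]
The second term is absent if the vorticity is continuous. By \eqref{E:Cartan},
\begin{equation}\label{E:K}
K_n(\lambda)m-R_\lambda(Pm\times\omega_0)\in dH^1_0(\cT).
\end{equation}

\begin{lemma}\label{L:K}
Let $n\in\mathbb Z$ and $k\ge0$. The following hold in $\re\lambda>0$.
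\begin{enumerate}
\item $K_n(\lambda):H^k_n\to H^{k+1}_n$ is bounded and holomorphic in $\lambda$.
\item If $1$ is an eigenvalue of $K_n(\lambda)$ on $L^2_n$, then $\lambda$ is an unstable eigenvalue with wave number $n$.
\item There is a meromorphic family $S_n(\lambda)$ of bounded operators on $H^k_n$ with $(\lambda-L)S_n(\lambda)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operator $G_n$ gains one derivative. On $\p\cT$, $R_\lambda$ multiplies $e^{ij\theta+in\ph}$ by $(\lambda+ij\nu(1))^{-1}$, so it gains one derivative for fixed $n$. Thus the argument of $E$ lies in $H^{k+3/2}(\p\cT)$, and $K_n''m\in H^{k+1}$.

(2) Let $m=K_nm\ne0$. Then $m$ is smooth by (1). If $Pm=0$, then $m\in dH_0^1$ by \eqref{E:K}, so $Am=0$ and $m=K_nm=0$. Hence $y=\tilde R_\lambda Pm\neq0$. By \eqref{E:comm} and \eqref{E:K}, $P(y\times\omega_0)=PK_nm=Pm$, which means $Ly=\lambda y$.

(3) $K_n(\lambda)$ is compact on $H^k_n$ and tends to $0$ in norm as $\re\lambda\to\infty$. By the analytic Fredholm theorem, $(1-K_n)^{-1}$ is meromorphic. Given $g$, put
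\[
m=(1-K_n(\lambda))^{-1}R_\lambda(g\times\omega_0),\qquad S_n(\lambda)g=y=\tilde R_\lambda(g+Pm).
\]
As in (2), $P(y\times\omega_0)=Pm$, and therefore $(\lambda-L)y=g$.
\end{proof}

\subsection{Unstable orbits in Lagrangian formulation}

\begin{proposition}\label{P:LP}
Under the assumptions of Theorem \ref{T:NL}, equation \eqref{E:semi} has a solution on some $(-\infty,t_0]$ with $y(t)=2\re(e^{\lambda t}y_\lambda)+O(e^{3\sigma t/2})$ in $H^k(\cT)$.
\end{proposition}

\begin{proof}
Let $C_1$ be a Lipschitz constant of $\cV$ on a small ball about $0$. Choose $C_2$ with $\|g\circ\Phi_{-\tau}\|_{H^k}\le C_2e^\tau\|g\|_{H^k}$ for $\tau\ge0$. Fix $N\ge2$ so large that $\gamma=(N+\frac12)\sigma\ge1+2C_1C_2$. We first construct
\[
y^N(t)=\sum_{1\le j+l\le N}e^{(j\lambda+l\bar\lambda)t}y_{jl}(t),\qquad y_{10}=y_\lambda,\quad y_{lj}=\overline{y_{jl}},
\]
where $j,l\ge0$ and $y_{jl}$ is a polynomial in $t$ with coefficients in $H^k_{(j-l)n}$.

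Insert this sum in the Taylor series of $\cV$. For $j+l\ge2$ and $\mu=j\lambda+l\bar\lambda$ we must solve $(\p_t+\mu-L)y_{jl}=\sum_pg_pt^p$. The right side is a polynomial determined by terms of lower order, and $g_p\in H^k_{(j-l)n}$ by equivariance. Since $\re\mu>0$, Lemma \ref{L:K}(3) provides the polynomial solution
\[
y_{jl}(t)=\operatorname*{Res}_{\zeta=\mu}\ e^{(\zeta-\mu)t}S_{(j-l)n}(\zeta)\sum_p\frac{p!\,g_p}{(\zeta-\mu)^{p+1}} .
\]
We use it for $j>l$, and its real part for $j=l$. Then
\[
e_N=y^N_t+U\cdot\nabla y^N-\cV(y^N)+U=O(\langle t\rangle^Ce^{(N+1)\sigma t})=o(e^{\gamma t})\quad\text{in }H^k\text{ as }t\to-\infty .
\]

The function $y^N+w$ solves \eqref{E:semi} if $w$ solves the Lyapunov--Perron equation
\[
w(t)=\int_{-\infty}^t\big[\cV(y^N+w)-\cV(y^N)-e_N\big](\tau)\circ\Phi_{\tau-t}\,d\tau .
\]
Consider continuous $w$ with $\sup_{t\le t_0}e^{-\gamma t}\|w(t)\|_{H^k}\le1$. For $t_0$ sufficiently negative, $y^N+w$ stays in the chosen ball and the contribution of $e_N$ has norm at most $\frac12$. The right side has Lipschitz constant at most $C_1C_2/(\gamma-1)\le\frac12$ in this norm. The contraction principle completes the proof.
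\end{proof}

\subsection{Unstable orbits in Eulerian formulation}

\begin{proof}[Proof of Theorem \ref{T:NL}]
Take $y$ from Proposition \ref{P:LP} and $u$, $X$ from Lemma \ref{L:equiv}. Since $\nabla\cdot u=0$, $\det DX=(\det DY)\circ\Phi_t$ is independent of $t$. Letting $t\to-\infty$ shows that it equals $1$. This proves (1). The $L^2$ bound in (2) follows from Lemma \ref{L:V}. If $\omega_0$ is smooth, then $\omega_Y\to\omega_0$ in $H^{k-1}(\R^3)$ by continuity of composition, which gives the rest of (2).

The set $\cO$ is closed in $L^2$, since copies of $U_0$ moving to infinity have constant norm and converge weakly to $0$. So if (3) fails, then $u(t_0)+We_z\in\cO$. Lipschitz solutions of finite energy are unique by the $L^2$ energy estimate. Hence $u(t,x)+We_z=U_1(x-ct)$ for some $U_1\in\cO$ and $c\in\R^3$. By (2), $c=0$ and $u\equiv U$. Then $X$ follows the flow of $U$, that is,
\[
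Y(t)=\Phi_{t-\tau}\circ Y(\tau)\circ\Phi_{\tau-t}.
\]
Evaluate this at an interior point of $\cT$, whose orbit stays away from $\p\cT$, and let $\tau\to-\infty$. The flow on $\cT$ has polynomially growing derivative, while $Y(\tau)-\id$ decays exponentially. Thus $Y(t)=\id$ for all $t$, which contradicts (1), since $n\neq0$ or $\lambda\notin\R$ implies that $e^{-\sigma t}\re(e^{\lambda t}y_\lambda)$ does not tend to $0$. In the remaining case $n=0$, $\lambda\in\R$, the same holds with $y_\lambda$ chosen real, as we always do.
\end{proof}

\section{Unstable eigenvalues: proof of Theorem \ref{T:Lin}}\label{S:Lin}

For $\beta\in\R$, the covector $\xi=\beta\,ds+d\ph$ is invariant under $\Phi_t$. Along the streamline labelled by $s$ consider the short-wave system
\begin{equation}\label{E:SW}
\dot m+(\nabla U)^Tm=bm,\qquad bm=-q\,\frac{\xi\times m}{|\xi|^2},
\end{equation}
where $(\nabla U)_{ij}=\p_jU_i$. It is real and traceless, has period $T(s)=2\pi/\nu(s)$, and has the periodic solution $m=\xi$. Its Floquet multipliers are therefore $1,\mu,\mu^{-1}$, with $\mu$ real or of modulus one.

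\begin{proposition}\label{P:crit}
Assume (R). Suppose that for some $s\in(0,1)$ and $\beta\in\R$, system \eqref{E:SW} has a multiplier $e^{\sigma_1T(s)}$ with $\sigma_1>0$. Let $0<\sigma_0<\sigma_1$ and $\delta>0$. Then for every sufficiently large $n$ there is an unstable eigenvalue with wave number $n$, $\re\lambda>\sigma_0$ and $|\im\lambda|<\delta$.
\end{proposition}

\subsection{Traces at large wave number}

We express $1$-forms in the coframe $(ds,s\,d\theta,d\ph)$. This identifies $L^2_n$ with $L^2((0,1),s\,ds)\otimes L^2(\mathbb T_\theta,\C^3)$, with norms equivalent uniformly in $n$. We use the latter norm. By \eqref{E:aa}, $\cL_U(s\,d\theta)=s\nu'ds$, so $\cL_U=\nu\p_\theta+Z(s)$ with $Z$ smooth and $Z^2=0$. Thus $R_\lambda$ acts on the Fourier mode $e^{ij\theta}$ as the matrix
\begin{equation}\label{E:Rj}
R_{\lambda,j}(s)=(\lambda+ij\nu(s)+Z(s))^{-1},\qquad |R_{\lambda,j}|+|\p_sR_{\lambda,j}|\lesssim\langle j\rangle^{-1}.
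\end{equation}
In this subsection $n\ge2$, and constants are independent of $n$ and locally uniform in $\re\lambda>0$.

In the same coframe $b$ is a continuous matrix function of $(s,\theta,\beta)\in[0,1]\times\mathbb T\times\R$, with $|b|\lesssim\langle\beta\rangle^{-1}$. On $L^2(\mathbb T,\C^3)$ define
\[
\cK(\lambda;s,\beta)=(\lambda+\nu(s)\p_\theta+Z(s))^{-1}b .
\]
This operator is continuous in the Hilbert--Schmidt norm, up to $s=0$ and $s=1$, and $\|\cK\|_{HS}\lesssim\langle\beta\rangle^{-1}$. It has the eigenvalue $1$ exactly when $e^{\lambda T(s)}$ is a multiplier of \eqref{E:SW}.

\begin{lemma}\label{L:HS}
We have $\|K_n'\|+\|K_n''\|_{HS}\lesssim1$, and $\|K_n(\lambda)\|\le C/\re\lambda$ for $\re\lambda\ge1$. If $J$ is $(0,1)$, $(0,\eta)$ or $(1-\eta,1)$, with $\eta\le\frac12$, then
\[
\|1_J(s)K_n'\|_{HS}^2\lesssim1+n|J| .
\]
\end{lemma}

\begin{proof}
The bound of $A:L^2\to H^1$ does not involve $n$. The Cartesian components of $Am$ have azimuthal frequencies at least $n-1$, so $n\|Am\|\lesssim\|m\|$. Hence
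\begin{equation}\label{E:G}
\|G_nm\|^2+n^{-2}\|\p_sG_nm\|^2\lesssim\|m\|^2 .
\end{equation}
On the functions of wave number $n$ in $H^{1/2}(\p\cT)$, $R_\lambda$ is diagonal with the square summable entries $(\lambda+ij\nu(1))^{-1}$. The first assertions follow.

By \eqref{E:Rj} and \eqref{E:G}, $\|1_JK_n'\|_{HS}^2\lesssim\sum_j\langle j\rangle^{-2}\|\iota\|_{HS}^2$. Here $\iota$ is the embedding into $L^2(J,s\,ds)$ of the space with squared norm $\int_J(|w|^2+n^{-2}|w'|^2)s\,ds$. The Neumann eigenvalues of $-s^{-1}\p_ss\p_s$ on $J$ are at least $cl^2/|J|^2$, $l=0,1,\dots$. So
\[
\|\iota\|^2_{HS}\le\sum_{l\ge0}\Big(1+\frac{cl^2}{n^2|J|^2}\Big)^{-1}\lesssim1+n|J|.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:trace}
For every integer $l\ge2$ and $\re\lambda>0$,
\[
\lim_{n\to\infty}\frac{2\pi}n\tr K_n(\lambda)^l=\int_0^1\int_\R\tr\cK(\lambda;s,\beta)^l\,d\beta\,ds .
\]
\end{lemma}

\begin{proof}
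By Lemma \ref{L:HS}, replacing $K_n$ by $K'=K_n'$ changes the trace by $O(\sqrt n)$. Let $\chi\in C_c^\infty(0,1)$, $0\le\chi\le1$, equal $1$ on $[\eta,1-\eta]$. The same lemma gives $|\tr(1-\chi^2)K'^l|\lesssim(n+\eta n^2)^{1/2}$. As $\eta$ is arbitrary, it suffices to prove
\begin{equation}\label{E:cut}
\frac{2\pi}n\tr(\chi K'^l\chi)\to\iint\chi(s)^2\tr\cK^l\,d\beta\,ds .
\end{equation}

Fix $g\in C_c^\infty(-1,1)$ with $\|g\|_{L^2}=1$, and put
\[
e_{a,\beta}(s)=s^{-1/2}n^{1/4}g(\sqrt n(s-a))e^{in\beta s}.
\]
By Plancherel's theorem these functions resolve the identity of $L^2((0,1),s\,ds)$ with the measure $\frac n{2\pi}da\,d\beta$ on $\R^2$. Let $w_{ji}$, $j\in\mathbb Z$, $1\le i\le3$, be the orthonormal Fourier basis of $L^2(\mathbb T,\C^3)$. The left side of \eqref{E:cut} equals
\begin{equation}\label{E:frame}
\iint\sum_{j,i}\langle K'^le,e\rangle\,da\,d\beta,\qquad e=\chi e_{a,\beta}\otimes w_{ji}.
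\end{equation}
For large $n$, only $a$ in a fixed compact subset of $(0,1)$ contribute.

We claim that for fixed $a\in(0,1)$, $\beta$, and $w\in L^2(\mathbb T,\C^3)$,
\begin{equation}\label{E:symbol}
\|K'(e_{a,\beta}\otimes w)-e_{a,\beta}\otimes\cK(\lambda;a,\beta)w\|\to0 .
\end{equation}
By density we may take $w$ smooth. The corresponding field on $\cT$ is $m=\alpha_ne^{in(\beta s+\ph)}$. Here $\alpha_n$ is supported away from $s=0$ and $s=1$, and $\|\nabla^i\alpha_n\|_{L^2}\lesssim n^{i/2}$. Thus $m_1=m/(n^2|\xi|^2)$ satisfies $-\Delta m_1=m+O(n^{-1/2})$ in $L^2_n$. Since $A(-\Delta m_1)=\curl m_1$ and $nA$ is bounded on $L^2_n$, we get
\[
nAm=i\,\xi\times m/|\xi|^2+O(n^{-1/2}),\qquad G_nm=bm+O(n^{-1/2}).
\]
Freezing $b$ and the matrices \eqref{E:Rj} at $s=a$ gives \eqref{E:symbol}. By iteration, each term in \eqref{E:frame} converges boundedly to $\chi(a)^2\langle\cK^lw_{ji},w_{ji}\rangle$.

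It remains to control the tails. We have $|\langle K'^le,e\rangle|\lesssim\|K'e\|\,\|K'^*e\|$ and
\[
\iint\sum_{j,i}\|K'e\|^2\,da\,d\beta\le\frac{2\pi}n\|K'\|_{HS}^2\lesssim1 .
\]
In $\langle m,K'^*e\rangle=\langle G_nm,R_{\lambda,j}^*e\rangle$ integrate by parts once in $s$ when $|\beta|\ge1$. By \eqref{E:Rj} and \eqref{E:G} this gives $\|K'^*e\|\le C_\chi\langle j\rangle^{-1}\langle\beta\rangle^{-1}$. By the Cauchy--Schwarz inequality, the part of \eqref{E:frame} with $|j|+|\beta|>\Lambda$ is $O(\Lambda^{-1/2})$, uniformly in $n$. This proves \eqref{E:cut}.
\end{proof}

\subsection{From short-wave growth to eigenvalues}

We use the following facts on the regularized determinant of a Hilbert--Schmidt operator $K$ \cite[Ch.~9]{Si}. The number $\det_2(1-K)$ is holomorphic in $K$ and vanishes exactly when $1$ is an eigenvalue. Moreover
\begin{equation}\label{E:det}
\log|{\det}_2(1-K)|\le\tfrac12\|K\|_{HS}^2,\qquad \log|{\det}_2(1-K)|=-\re\sum_{l\ge2}\frac{\tr K^l}l\quad\text{if }\|K\|<1 .
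\end{equation}

\begin{proof}[Proof of Proposition \ref{P:crit}]
We may assume $\delta<\frac12\min\nu$. Choose $\Lambda>\sigma_1$ such that $\|K_n\|,\|\cK\|\le\frac12$ for $\re\lambda\ge\Lambda$. On the rectangle $Q=\{\sigma_0<\re\lambda<\Lambda+1,\ |\im\lambda|<\delta\}$ define
\[
F_n(\lambda)=\frac{2\pi}n\log|{\det}_2(1-K_n(\lambda))|,\qquad F(\lambda)=\int_0^1\int_\R\log|{\det}_2(1-\cK(\lambda;s,\beta))|\,d\beta\,ds .
\]
By Lemma \ref{L:HS} and \eqref{E:det}, $F_n\le C$ on $Q$. In the part of $Q$ where $\re\lambda>\Lambda$ we have $|\tr K_n^l|\le Cn2^{-l}$, so $F_n\to F$ there by Lemma \ref{L:trace}.

Suppose that $Q$ contains no unstable eigenvalue with wave number $n$, for infinitely many $n$. By Lemma \ref{L:K}(2) these $F_n$ are harmonic on $Q$. By Harnack's inequality a subsequence converges to a harmonic function $H$ on $Q$, and $H=F$ for $\re\lambda>\Lambda$.

If $\det_2(1-\cK)$ vanishes at $\lambda\in Q$, then $e^{\lambda T(s)}$ is a multiplier of modulus greater than one. It is therefore real, so $\im\lambda\in\frac12\nu(s)\mathbb Z$, and hence $\lambda$ is real. This also holds at $s=0$, where the multipliers have the same form by continuity. Consequently the integrand of $F$ is harmonic on $Q\setminus\R$. It is $O(\langle\beta\rangle^{-2})$ locally uniformly there, by \eqref{E:det} for large $|\beta|$ and by compactness for bounded $\beta$. Thus $F$ is harmonic on both components of $Q\setminus\R$, and unique continuation gives $F=H$ on $Q\setminus\R$.

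Take a small closed disc in $Q$ with center $\lambda_0\notin\R$ and radius $\tau$, containing $\sigma_1$ in its interior. Its boundary meets $\R$ in two points only. So the mean of $F$ over the boundary equals $H(\lambda_0)=F(\lambda_0)$. On the other hand, Fubini's theorem applies by the upper bound in \eqref{E:det}, and Jensen's formula shows that this mean exceeds $F(\lambda_0)$ by
\[
\int_0^1\int_\R\sum_{\zeta}\log\frac\tau{|\zeta-\lambda_0|}\,d\beta\,ds .
\]
The sum is over the zeros $\zeta$ of $\det_2(1-\cK(\cdot\,;s,\beta))$ in the disc. The multiplier $e^{\sigma_1T}$ is simple and persists under small changes of $(s,\beta)$. So the sum is positive on an open set, which is a contradiction.
\end{proof}

\subsection{Non-circular centers}

The next lemma is the classical elliptic instability \cite{Ba,Wa}; its reduction to a Hill equation goes back to \cite{Wa,BHL}. We include a proof, since we need every eccentricity and the sign of the multiplier. Together with Proposition \ref{P:crit} it proves Theorem \ref{T:Lin}.

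\begin{lemma}
Under (R) and (E) there is $\beta$ such that \eqref{E:SW} has a real multiplier greater than $1$ for all small $s>0$.
\end{lemma}

\begin{proof}
By continuity it suffices to treat the limit system at $s=0$. At $x_c$ we have $U=0$, so $\nabla U$ reduces to a traceless matrix $M$ on the meridional plane. Rescale time so that $\det M=1$. Then $M^2=-1$ and $T=2\pi$. With $J=e_\ph\times$ and $\omega_c=rq|_{x_c}$ we have $M-M^T=\omega_cJ$.

Write $\xi=\eta(t)+\kappa e_\ph$, where $\dot\eta=-M^T\eta$, so that $\ddot\eta=-\eta$. The right side of \eqref{E:SW} is $-\omega_c\kappa\,\xi\times m/|\xi|^2$, which is unchanged when $\xi$ is multiplied by a constant. So for $\beta>0$ we may normalize
\[
|\eta|^2+|\dot\eta|^2=2,\qquad|\eta|^2=1+e\cos2t,\qquad0\le e<1 ,
\]
and then $\kappa$ takes every value in $(0,\infty)$ as $\beta$ varies. Condition (E) says that $e>0$.

Modulo $\xi$, represent $m$ by the meridional vector $p=m-\kappa^{-1}(m\cdot e_\ph)\xi$. Then
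\[
\dot p=-M^Tp+\omega_c|\xi|^{-2}\big((J\eta\cdot p)\eta-\kappa^2Jp\big).
\]
For $w=\eta\cdot p$ this gives
\[
\dot w=-(M+M^T)\eta\cdot p+\omega_cJ\eta\cdot p=2\dot\eta\cdot p .
\]
Thus $p\mapsto(w,\dot w)$ is an invertible $2\pi$-periodic change of variables. Differentiate again, and use $M\dot\eta=\eta+\omega_cJ\dot\eta$ and $|\eta|^2\dot\eta-(\eta\cdot\dot\eta)\eta=(J\eta\cdot\dot\eta)J\eta$. We find
\[
\ddot w=-4w+2\omega_c|\xi|^{-2}\big((\eta\cdot\dot\eta)J\eta-|\eta|^2J\dot\eta\big)\cdot p=-4w+2\omega_c(J\eta\cdot\dot\eta)|\xi|^{-2}w .
\]
Since $\omega_cJ\eta\cdot\dot\eta=(M-M^T)\eta\cdot\dot\eta=|\eta|^2+|\dot\eta|^2=2$, we arrive at
\begin{equation}\label{E:Hill}
\ddot w+Q_\kappa w=0,\qquad Q_\kappa(t)=4-\frac4{1+\kappa^2+e\cos2t}.
\end{equation}

The function $Q_\kappa$ is even, $\pi$-periodic, and strictly decreasing on $[0,\frac\pi2]$. Let $\mu_1(\kappa)$ be the lowest eigenvalue of $-\p_t^2-Q_\kappa$ on $(0,\frac\pi2)$ with $\dot w(0)=w(\frac\pi2)=0$. Let $\mu_2(\kappa)$ be the lowest one with $w(0)=\dot w(\frac\pi2)=0$. The eigenfunctions extend by reflection to $\pi$-antiperiodic ones with one zero per period. By oscillation theory \cite[Ch.~II]{MW}, $\mu_1$ and $\mu_2$ are the endpoints of the first instability interval.

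Replace the positive eigenfunction for $\mu_2$ by its decreasing rearrangement. The new function vanishes at $\frac\pi2$, has the same $L^2$ norm, no larger $\int\dot w^2$, and strictly larger $\int Q_\kappa w^2$. Hence $\mu_1<\mu_2$. For $\kappa=0$, \eqref{E:Hill} has the positive periodic solution $1+e\cos2t$, so $\mu_1(0)>0$. As $\kappa\to\infty$, both eigenvalues tend to $-3$. Thus $\mu_1+\mu_2=0$ for some $\kappa>0$, and there $\mu_1<0<\mu_2$. For this $\kappa$, \eqref{E:Hill} has a multiplier less than $-1$ over the time $\pi$. Its square is the required multiplier over $T=2\pi$.
\end{proof}

\section{Thin vortex rings: proof of Theorem \ref{T:thin}}\label{S:thin}

The ellipticity of a thin core has size $\ep^2\log(1/\ep)$, as is known from the expansions in \cite{Fr72}. We derive what we need from \eqref{E:thin} alone. In this section $(s,\theta)$ are the polar coordinates of $x\in\R^2$ and $B_R=\{|x|<R\}$. We put $h=1+\ep x_1$, write $\Psi=\Psi_\ep$ and $f=f_\ep$, and extend $f$ by zero to negative arguments.

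By \eqref{E:thin}, the zero set of $\Psi$ in $\bar B_3$ is a graph over the unit circle and $D$ is its interior. So \eqref{E:ring} becomes
\begin{equation}\label{E:GS}
-\Delta\Psi=f(\Psi)+\ep S\quad\text{in }B_3,\qquad S=(2x_1+\ep x_1^2)f(\Psi)-h^{-1}\p_1\Psi .
\end{equation}
In the limit $-\Delta\Psi_0=f_0(\Psi_0)1_{B_1}$, and we extend $\Psi_0$ to $\R^2$ as a radial harmonic function outside $B_1$. Near $0$ the convergence holds in $C^2$ by elliptic regularity, and $D^2\Psi_0(0)$ is negative definite. Elsewhere $\nabla\Psi_0\ne0$. Hence $0$ is the only critical point of $\Psi$ in $\bar D$, and it is nondegenerate. Next, $\p D$ is $C^{1,\alpha}$. If it is $C^{l,\alpha}$, the Schauder estimates for volume potentials give $\Psi\in C^{l+1,\alpha}(\bar D)$, so the level curve $\p D$ is $C^{l+1,\alpha}$. This proves (R). Condition (E) is contained in the following proposition.

\begin{proposition}
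For small $\ep$, $\ |\p_1^2\Psi(0)-\p_2^2\Psi(0)|\ge c\,\ep^2\log(1/\ep)$, with $c>0$ independent of $\ep$.
\end{proposition}

\begin{proof}
Let $\bar\Psi$ be the radial $C^1$ solution of $-\Delta\bar\Psi=f(\bar\Psi)$ with $\bar\Psi(0)=\Psi(0)$. It converges to $\Psi_0$ in $C^1(\bar B_3)$ and vanishes at a radius $s_\ep\to1$. Put
\[
w=\Psi-\bar\Psi,\qquad g=f(\Psi)-f(\bar\Psi),\qquad \delta=\|w\|_{L^\infty(B_3)}\to0 .
\]
Then $w(0)=0$ and $\nabla w(0)=0$. The function $g$ is supported in $B_{3/2}$, and
\begin{equation}\label{E:g}
|g|\le C\delta+C1_{\{|s-s_\ep|\le C\delta\}} .
\end{equation}
We denote by $\cN$ the convolution with $-\frac1{2\pi}\log|x|$.

\smallskip\noindent
\emph{Step 1. The field outside the core.} With $h'=1+\ep x_1'$, the Biot--Savart law is
\[
\Psi(x)=\frac1{2\pi}\int_Dh^{1/2}h'^{3/2}\,\mathcal F\Big(\frac{\ep^2|x-x'|^2}{hh'}\Big)f(\Psi(x'))\,dx'+c_1h^2+c_0 ,
\]
where $c_0,c_1$ are constants. The kernel has the classical expansion (see, e.g., \cite{GSv})
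\[
\mathcal F(a)=\int_0^\pi\frac{\cos\tau\,d\tau}{\sqrt{2-2\cos\tau+a}}=\Big(1+\frac{3a}{16}\Big)\log\frac8{\sqrt a}-2-\frac a{16}+O(a^2|\log a|),
\]
which may be differentiated. For $2\le|x|\le3$ and $|x'|\le\frac32$ it gives
\[
h^{1/2}h'^{3/2}\mathcal F=h'^{3/2}\Big(h^{1/2}+\frac{3\ep^2}{16}|x-x'|^2\Big)\log\frac1\ep+\log\frac8{|x-x'|}-2+2\pi\ep\,\mathcal F_1(x,x')+O(\ep^2),
\]
where $\mathcal F_1$ is smooth and $\mathcal F_1(-x,-x')=-\mathcal F_1(x,x')$. Now use $h^{1/2}=\frac34+\frac14h^2-\frac38\ep^2x_1^2+O(\ep^3)$ and $\bar\Psi=\cN f(\bar\Psi)+\text{const}$. We obtain an affine function $\ell$ such that, in $C^1(\bar B_3\setminus B_2)$,
\begin{equation}\label{E:out}
w=\cN g+\ell+\frac\ep2(\p_1\ell)x_1^2-\gamma(x_1^2-x_2^2)+\ep\int\mathcal F_1f(\Psi)\,dx'+O(\ep^2).
\end{equation}
Here
\[
\gamma=\frac{3\Gamma}{32\pi}\,\ep^2\log\frac1\ep,\qquad\Gamma=\int_Dh^{3/2}f(\Psi)\,dx\to-2\pi\Psi_0'(1)>0 .
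\]

\smallskip\noindent
\emph{Step 2. Linearization.} Consider a density bounded by $1$ on a circle $|x'|=s'\le\frac32$. The gradient of its potential is $O(1+|\log|s-s'||)$. The identity $2x\cdot(x-x')=|x-x'|^2+|x|^2-|x'|^2$ and the integral of the Poisson kernel show that $s\p_s$ of the potential is bounded. Superposing circles and using \eqref{E:g}, we get
\[
\|\cN g\|_{W^{1,4}(B_3)}+\|s\p_s\cN g\|_{L^\infty(B_3)}\lesssim\delta .
\]
Then \eqref{E:out} shows that the coefficients of $\ell$ are $O(\delta+\ep)$. The function $w-\cN g-\ell$ has Laplacian $O(\ep)$ in $B_3$ and boundary values $O(\ep)$. So
\begin{equation}\label{E:in}
w=\cN g+\ell+O(\ep)\quad\text{in }C^0(\bar B_3)\cap C^1(\bar B_2).
\end{equation}
In particular $|\p_sw|\lesssim\delta+\ep$ near $\p D$. Since $\bar\Psi$ is bounded in $C^{1,1}$, the curve $\p D$ is given by
\[
s=s_\ep+w(s_\ep,\theta)/|\bar\Psi'(s_\ep)|+O(\delta(\delta+\ep)).
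\]
Also $g=f'(\bar\Psi)w1_{\{s<s_\ep\}}+f(0+)(1_D-1_{\{s<s_\ep\}})+O(\delta^2)$ in $L^1$. Define the radial measure
\[
V_\ep=f'(\bar\Psi)1_{\{s<s_\ep\}}+\frac{f(0+)}{|\bar\Psi'(s_\ep)|}\,\mathsf m_\ep ,
\]
where $\mathsf m_\ep$ is arc length on $\{s=s_\ep\}$. Then, for Lipschitz test functions $\zeta$,
\begin{equation}\label{E:quad}
\Big|\int(g-V_\ep w)\zeta\Big|\lesssim\delta(\delta+\ep)\|\zeta\|_{W^{1,\infty}} .
\end{equation}

\smallskip\noindent
\emph{Step 3. We have $\delta\lesssim\ep$.} Otherwise $\ep/\delta\to0$ along a sequence. By \eqref{E:in} a subsequence of $w/\delta$ converges uniformly on $\bar B_3$ to some $w_*\ne0$. By \eqref{E:quad}, $w_*=\cN(V_0w_*)+\ell_*$ with $\ell_*$ affine, and this formula extends $w_*$ to $\R^2$. Near $0$ we have $|\Delta w|\lesssim\delta$, so the convergence is $C^1$ there, and $w_*(0)=0$, $\nabla w_*(0)=0$.

Each angular Fourier coefficient of $w_*$ of order $j\ge0$ is a multiple of the solution $\phi_j\sim s^j$ of
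\begin{equation}\label{E:ode}
-\phi''-\phi'/s+j^2\phi/s^2=V_0\phi .
\end{equation}
For $j=0,1$ the multiple is zero, by the conditions at the origin. For $j\ge2$ the coefficient is $O(s^{-j})$ at infinity. However, $\phi_1$ is a positive multiple of $-\Psi_0'$, and
\[
\big(s\phi_1^2(\phi_j/\phi_1)'\big)'=(j^2-1)\phi_1\phi_j/s .
\]
So $\phi_j/\phi_1$ is positive and increasing, and $\phi_j\ge c/s$ for $s>1$. Thus all the coefficients vanish, contrary to $w_*\ne0$.

\smallskip\noindent
\emph{Step 4. The second harmonic.} Write $[\,\cdot\,]=\frac1\pi\int_0^{2\pi}\cdot\,\cos2\theta\,d\theta$ and $w_2=[w]$. At $s=0$,
\[
w_2=\tau s^2+O(s^3),\qquad w_2'=2\tau s+O(s^2),\qquad\tau=\tfrac14(\p_1^2\Psi-\p_2^2\Psi)(0).
\]
Let $\phi$ solve \eqref{E:ode} with $j=2$ and $V_\ep$ in place of $V_0$, with $\phi=s^{-2}$ for $s>s_\ep$. It is uniformly Lipschitz on $[\frac14,2]$ and satisfies $|\phi|\lesssim s^{-2}$. As $s\to0$, we have $s^2\phi\to\alpha_\ep$ and $s^3\phi'\to-2\alpha_\ep$ for some $\alpha_\ep=O(1)$. By \eqref{E:GS},
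\begin{equation}\label{E:Wr}
s(w_2\phi'-w_2'\phi)\big|_{s=2}+4\tau\alpha_\ep=\int_0^2[\,g-V_\ep w+\ep S\,]\,\phi\,s\,ds .
\end{equation}

The function $\bar S=2x_1f(\bar\Psi)-\p_1\bar\Psi$ is odd, so $[\bar S]=0$. By Steps 2 and 3, $S-\bar S=O(\ep)$ in $L^1(B_2)$. Interior estimates give $w=O(\ep)$ in $C^{1,1/2}(\bar B_{1/2})$. Hence $g-V_\ep w+\ep(S-\bar S)=O(\ep^2)$ in $C^{1/2}(\bar B_{1/2})$, and its second harmonic is $O(\ep^2s^{1/2})$ there. Split the integral in \eqref{E:Wr} by a cutoff, using this bound near $0$ and \eqref{E:quad} elsewhere. We conclude that it is $O(\ep^2)$.

In \eqref{E:out} we have $\ep\,\p_1\ell=O(\ep^2)$. Replacing $f(\Psi)$ by $f(\bar\Psi)$ in the integral term costs $O(\ep^2)$ and makes that term odd in $x$. Therefore $w_2=\text{const}\cdot s^{-2}-\gamma s^2+O(\ep^2)$ in $C^1([2,3])$, and the first term in \eqref{E:Wr} is $4\gamma+O(\ep^2)$. Thus
\[
\tau\alpha_\ep=-\gamma+O(\ep^2).
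\]
Since $\alpha_\ep$ is bounded and $\gamma\ge c\,\ep^2\log(1/\ep)$, the proposition follows.
\end{proof}

For Kelvin's ring, $\Gamma\to\pi$ and $\alpha_\ep\to\frac12$. The ratio of the axial to the radial semi-axis of the central streamlines is then $1+(\frac34+o(1))\ep^2\log(1/\ep)$.

\end{document}
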